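\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\G}{\Gamma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cW}{\mathcal{W}}

\title[Missing chambers and critical exponents]{Missing chambers and critical exponents for actions on $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every real number $p>2$ there is a finitely generated group which has the fixed point property on $L^q$-spaces for all $1<q<p$ and acts on $\ell^p$ with unbounded orbits. This determines the set of critical exponents of Kazhdan groups. The critical exponents of hyperbolic groups are shown to be dense in $[2,\infty)$. The groups are obtained by removing chambers at random from a complex of dimension 2.
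\end{abstract}

\maketitle

We construct groups whose fixed point property on $L^p$-spaces stops at a prescribed value of $p$. Let us recall the problem before outlining the construction, which occupies \S\ref{S-description} to \S\ref{S-II}.

For $1<p<\infty$, a countable group $\G$ has \emph{property $FL^p$} if all its affine isometric actions on real $L^p$-spaces have a fixed point. For $p\leq 2$ this is equivalent to Kazhdan's property T, and by an argument of Fisher and Margulis a Kazhdan group also has $FL^p$ for $p$ slightly larger than 2 (see \cite{BFGM} for both facts). The dependence on $p$ was raised as a problem by Chatterji, Dru\c{t}u and Haglund \cite{CDH}; see also \cite{DM,Nowak}. Marrakchi and de la Salle \cite{MS} proved that $FL^p$ implies $FL^q$ for $q<p$. Thus a Kazhdan group has a \emph{critical exponent}
\[
p(\G):=\sup\{p\mid \G\text{ has }FL^p\}\in(2,\infty],
\]
and the remaining problem is:

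\begin{center}
Which numbers are of the form $p(\G)$?
\end{center}

\noindent There is a parallel problem for the infimum $p'(\G)$ of those $p>1$ for which $\G$ has a proper action on an $L^p$-space.

The value $\infty$ is taken by lattices in simple Lie groups of higher rank \cite{BFGM} and by Gromov's monsters \cite{NS}. For an infinite hyperbolic group both exponents are finite \cite{Yu,Bourdon}, and for a lattice in $\mathrm{Sp}(n,1)$ they are at most $4n+2$ \cite{CTV}. The closest earlier results concern random groups in the triangular model. Dru\c{t}u and Mackay \cite{DM} showed that their critical exponents tend to infinity with the number of generators. The lower bound was improved by de Laat and de la Salle \cite{LS} and by Oppenheim \cite{Opp}, whose bound matches the upper bound up to a multiplicative constant. To our knowledge no finite critical exponent has been determined so far, nor was it known whether the properties $FL^p$, $p\geq2$, are pairwise distinct, or whether critical exponents accumulate at 2.

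\begin{theorem}\label{T-all}
Let $p>2$ be a real number. There is a finitely generated torsion-free group $\G$ which has property $FL^q$ for every $1<q<p$, and which has an affine isometric action with unbounded orbits on $\ell^r$ for every $p\leq r<\infty$. In particular $p(\G)=p$, and the set of critical exponents of Kazhdan groups is $(2,\infty]$.
\end{theorem}

There are only countably many hyperbolic groups. For them we obtain a dense set of values, and the actions are proper.

\begin{theorem}\label{T-hyp}
Let $2\leq q<p$. There is an infinite torsion-free hyperbolic group $\G$ which has property $FL^r$ for every $1<r\leq q$, and which has an affine isometric action on $\ell^p$ such that
\[
\|g\cdot 0\|_p^p\geq c\,|g|\qquad(g\in\G),
\]
where $c>0$ and $|g|$ is the word length. In particular $q\leq p(\G)\leq p'(\G)\leq p$.
\end{theorem}

\begin{corollary}\label{C-proper}
Every real number $p>2$ is equal to $p'(\G)$ for some countable group $\G$.
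\end{corollary}

One step of our construction parallels an idea of Barr\'e and Pichot \cite{BP}. They remove chambers at random from finite quotients of Euclidean buildings. This moves the geometry towards rank one, while the spectral gap of the links, and therefore property T, survives. Their estimate rests on the fact that each link loses a bounded number of chambers. We use a similar estimate for other deterministic data, at a much higher rate of removal, and follow an $L^q$ inequality through the process.

The deterministic data is a ``tower'' of $n$ floors of triangles $c=ab$, where $(a,b)$ ranges over all pairs of letters from the floor below. A uniform letter of the top floor is the position of a random walk after $2^n$ steps. We remove most of the triangles at random, and then a bounded number at each vertex of the link, to get rid of its short cycles. As far as the $q$-th moment of an action on $L^q$ can tell, the top floor is still a random walk. On the other hand it is now so small that each of its letters can be declared equal to a short word, of length $L$, without leaving nonpositive curvature. In the absence of a fixed point this forces, roughly,
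\[
2^n\lesssim L^q.
\]
Conversely, if $2^n$ is somewhat smaller than $L^p$, then the complex contains branching walls which define an action on $\ell^p$. The critical exponent is therefore close to $n/\log_2L$.

Several other ingredients are borrowed. The words of a perforated tower are those of the pseudorandom generator of Impagliazzo, Nisan and Wigderson \cite{INW} (see also \cite{RV}). Passing from spectral gaps to $L^q$ inequalities goes back to Matou\v{s}ek \cite{Mat}. The martingale argument of \S\ref{S-fixed} is that of Naor and Silberman \cite{NS}. Our walls are a weighted version of those of Wise \cite{Wise}, and branching cocycles were used to bound conformal dimension in \cite{BK,Mackay}.

Towers are defined in \S\ref{S-description} and constructed in \S\ref{S-removing}. Fixed points are found in \S\ref{S-fixed} and walls in \S\ref{S-walls}. Theorem \ref{T-all} is proved in \S\ref{S-I}, and Theorem \ref{T-hyp} and Corollary \ref{C-proper} in \S\ref{S-II}.

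We do not prove that the actions in Theorem \ref{T-all} are proper, which leaves the following open.

\begin{question}
Given $p>2$, is there a finitely generated group with $p(\G)=p'(\G)=p$?
\end{question}

\tableofcontents

\section{Description of the groups}\label{S-description}

Our presentations have two kinds of generators, \emph{base} and \emph{composite}. The base generators are partitioned into finite sets called \emph{alphabets}. A \emph{letter} is a generator or the inverse of a generator, and we write $S^\pm:=S\cup S^{-1}$.

\begin{definition}
A \emph{tower} of height $n$ and length $L\geq7$ over an alphabet $S$ consists of:
\begin{itemize}
\item sets $U_0=S^\pm$ and $U_{i+1}\subset U_i\times U_i$ for $0\leq i<n$, called \emph{floors}. Each $c=(a,b)\in U_{i+1}$ is a composite generator, subject to the relation $c=ab$ (a \emph{triangle}, or \emph{chamber});
\item for each $c\in U_n$, one relation $c=z_1\cdots z_L$ with $z_j\in S$ (a \emph{cap}).
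\end{itemize}
\end{definition}

The presentations considered below consist of at most one tower over each alphabet, and possibly of some relations $s=z_1\cdots z_7$ between base generators (\emph{octagons}). Caps and octagons are called \emph{long} relations.

The link $\Lk$ of the vertex of the presentation complex is a graph on the set of letters. A cyclic relator $x_1\cdots x_m$ contributes the $m$ edges $\{x_j^{-1},x_{j+1}\}$, called \emph{corners}. A triangle $c=ab$ has the corners
\[
\{a^{-1},b\},\qquad \{c,a\},\qquad\{c^{-1},b^{-1}\}.
\]
We call the last two \emph{sharp}. All other corners, including those of long relations, are \emph{blunt}.

Define the first base letter $\alpha(u)$ of a letter $u$ by $\alpha(u)=u$ for base letters, and by $\alpha(c)=\alpha(a)$ and $\alpha(c^{-1})=\alpha(b^{-1})$ if $c=(a,b)$. Every composite letter is joined by exactly one sharp corner to a letter of the floor below. Hence the sharp corners form a forest whose components are the fibres of $\alpha$.

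\begin{definition}
The \emph{corner graph} $\Lambda$ is obtained from $\Lk$ by contracting this forest. Its vertices are the base letters, and it has one edge $\{\alpha(u),\alpha(u')\}$ for each blunt corner $\{u,u'\}$. The presentation is \emph{sparse} if $\Lambda$ has no cycle of length at most 6 (in particular, no loop or multiple edge).
\end{definition}

In a sparse presentation, every cycle of $\Lk$ contains at least seven blunt corners.

The complete tower, in which $U_{i+1}=U_i\times U_i$, is far from sparse: each floor contributes a complete bipartite graph to the link. The next definition says what must be left of these graphs once chambers have been removed. Finite sets carry the uniform probability measure.

\begin{definition}
Let $U$ be a finite set and $0<\lambda\leq1$. A nonempty subset $R\subset U\times U$ is \emph{$\lambda$-uniform} if the matrix $T=\frac{|U|}{|R|}\mathbf 1_R$ has all its row and column sums in $[1-\lambda,1+\lambda]$, and if $\|T-\E\|\leq\lambda$ on $L^2(U)$, where $\E$ is the projection onto the constants.
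\end{definition}

\begin{proposition}\label{P-tower}
Fix $n\geq1$, $L\geq7$ and $0<\lambda\leq 1$. For every sufficiently large $N$ there is a tower of height $n$ and length $L$ over an alphabet $S$ of size $N$ such that:
\begin{enumerate}
\item the presentation is sparse, and all degrees in $\Lambda$ are at most $N^{1/10}$;
\item $U_{i+1}$ is a $\lambda$-uniform subset of $U_i\times U_i$ for every $i<n$;
\item each generator in $S$ occurs at most $3L|U_n|/N$ times in the right-hand sides of the caps.
\end{enumerate}
\end{proposition}

\section{Removing chambers at random}\label{S-removing}

We begin with the long relations, which can be chosen greedily.

\begin{lemma}\label{L-long}
In a sparse presentation, let $u$ be a letter and $z_1,\dots,z_L$ be base generators, $L\geq7$. Assume that the $L+1$ sets
\[
\{\alpha(u),\alpha(u^{-1})\},\ \{z_1,z_1^{-1}\},\ \dots,\ \{z_L,z_L^{-1}\}
\]
are pairwise at distance at least 6 in $\Lambda$. Then the presentation remains sparse when the relation $u=z_1\cdots z_L$ is added.
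\end{lemma}

\begin{proof}
The $L+1$ new edges join these sets in cyclic order. Consider a cycle of length at most 6 which contains a new edge. Each of its maximal arcs of old edges has length at most 5, so it begins and ends in the same set. The new edges of the cycle therefore form a closed path without repeated edges in a cycle of length $L+1$. There must be $L+1>6$ of them, a contradiction.
\end{proof}

Suppose that we need one relation $u=z_1\cdots z_L$ for each $u$ in a finite set $U$, with the $z_j$ in an alphabet of size $N\leq L|U|$. The \emph{greedy procedure} chooses the $z_j$ one at a time, subject to the distance condition of Lemma \ref{L-long}, and skips the generators which have already been used at least $2L|U|/N$ times. The second rule excludes at most $N/2$ generators. The first excludes at most $2L\beta$, where $\beta$ bounds the size of the balls of radius 5 around the vertices concerned. So the procedure can be completed provided that
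\begin{equation}\label{E-greedy}
4L\beta<N
\end{equation}
holds throughout. Each generator $z$ is then used at most $3L|U|/N$ times. Each use adds 1 to the degrees of $z$ and $z^{-1}$, and each relation adds 1 to the degrees of $\alpha(u)$ and $\alpha(u^{-1})$.

For the triangles we use the matrix Bernstein inequality \cite[Theorem 1.6]{Tropp}. If $Z_t$ are independent centred $m\times m$ random matrices with $\|Z_t\|\leq2$, and if $\sum\E Z_tZ_t^*$ and $\sum\E Z_t^*Z_t$ have norm at most $\sigma^2$, then
\[
\mathbb P\Big(\big\|\sum Z_t\big\|\geq x\Big)\leq 2m\exp\Big(-\frac{x^2}{2\sigma^2+4x/3}\Big).
\]

\begin{proof}[Proof of Proposition \ref{P-tower}]
Put $\delta=1/(20n)$. Implied constants depend only on $n$ and $L$, and $N\to\infty$. We construct the floors inductively, so that the presentation is sparse at each step and the following holds: every element of $U_j$ is the first coordinate of between $N^\delta/2$ and $2N^\delta$ elements of $U_{j+1}$, and likewise for the second coordinate.

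Suppose that $U_0,\dots,U_i$ have been constructed. Then $m:=|U_i|$ is of order $N^{1+i\delta}$. Moreover, for each base letter $s$,
\begin{equation}\label{E-fibre}
|\{a\in U_i\mid \alpha(a)=s\text{ or }\alpha(a^{-1})=s\}|=O(N^{i\delta})=O(m/N),
\end{equation}
and the degrees in $\Lambda$ are $O(N^{1/20})$. Assume that $i<n$.

\emph{First removal.} Among the $m^2$ chambers in $U_i\times U_i$ we keep only $M=\lceil mN^\delta\rceil$, say $(a_t,b_t)$ for $1\leq t\leq M$, chosen uniformly and independently. Let $B$ be the $m\times m$ matrix which counts them. Apply the Bernstein inequality with $\sigma^2=M/m$ and $x=N^{3\delta/4}$, and the Chernoff bound to each row and column. With probability tending to 1,
\begin{equation}\label{E-B}
\|B-\E B\|\leq N^{3\delta/4},\qquad\text{all line sums of $B$ are }(1+o(1))N^\delta.
\end{equation}

\emph{Second removal.} Let $\Lambda_t$ be the graph obtained by adding to $\Lambda$ the edges of the first $t-1$ chambers. Call the $t$-th chamber \emph{bad} if $\alpha(a_t^{-1})$ and $\alpha(b_t)$ are at distance at most 5 in $\Lambda_t$. We remove the bad chambers, and let $U_{i+1}$ be the set of those which remain. They are distinct, and the presentation is still sparse.

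We claim that, with probability tending to 1, each row and each column of $B$ contains at most one bad chamber. Fix $a\in U_i$. Let $\mathcal E_t$ be the event that $a_t=a$, that the $t$-th chamber is bad, and that no row or column contains more than $2N^\delta$ of the first $t-1$ chambers. Under the last condition, $\Lambda_t$ has degrees $O(N^{1/20})$ by \eqref{E-fibre}, so its balls of radius 5 have $O(N^{1/4})$ vertices. Using \eqref{E-fibre} again, the probability of $\mathcal E_t$ conditionally on the first $t-1$ chambers is $O(m^{-1}N^{-3/4})$. Hence the probability that two of the events $\mathcal E_t$ occur is
\[
O\big((Mm^{-1}N^{-3/4})^2\big)=O(N^{-7/5}).
\]
Columns are treated in the same way. There are $O(N^{21/20})$ rows and columns, so the claim follows from a union bound and \eqref{E-B}.

The second removal therefore changes $B$ by a matrix of norm at most 1, and changes each line sum by at most 1. In particular $|U_{i+1}|=(1-o(1))M$. By \eqref{E-B}, the set $U_{i+1}$ is $\lambda$-uniform for large $N$, and the inductive hypothesis is satisfied.

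Once $U_n$ has been constructed, we add the caps by the greedy procedure. By \eqref{E-fibre} and the bound on the number of uses, all degrees remain $O(N^{1/20})$. Thus \eqref{E-greedy} holds for large $N$, and we obtain (1) and (3).
\end{proof}

\section{Fixed points}\label{S-fixed}

We first check that the removal of chambers is almost invisible to $q$-th moments. For $R\subset U\times U$, write $\E_R$ for the average over $(a,b)\in R$, and $\E_0$ for the average over $U\times U$.

\begin{lemma}\label{L-sparsify}
For every $p\geq2$ and $\e>0$ there is $\lambda>0$ with the following property. If $R\subset U\times U$ is $\lambda$-uniform, $2\leq q\leq p$, and $F,H$ are maps from $U$ to an $L^q$-space, then
\[
\E_R\|F(a)-H(b)\|^q\geq(1-\e)\,\E_0\|F(a)-H(b)\|^q.
\]
\end{lemma}

\begin{proof}
Both sides are integrals over the underlying measure space, so we may assume that $F$ and $H$ are real valued. After a common translation and a dilation, $H$ has mean zero and $\E_0|F(a)-H(b)|^q=1$. Then $\|F\|_q\leq1$ by Jensen's inequality, and hence $\|H\|_q\leq2$. Below, $C$ denotes constants which depend only on $p$.

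The operator $T-\E$ has norm at most $\lambda$ on $L^2$, and at most 3 on $L^1$ and $L^\infty$. By the Riesz--Thorin theorem, for $r\in\{q,q'\}$,
\begin{equation}\label{E-mix}
|\E_R\,\varphi(a)\psi(b)-\E_0\,\varphi(a)\psi(b)|\leq3\lambda^{2/p}\|\varphi\|_{r'}\|\psi\|_r ,
\end{equation}
where primes denote conjugate exponents. Write $|x-y|^q=|x|^q+|y|^q+\rho(x,y)$. Then
\[
|\rho(x,y)|\leq C(|x|^{q-1}|y|+|x||y|^{q-1}).
\]
By the condition on line sums, the two averages of $|F(a)|^q+|H(b)|^q$ differ by at most $C\lambda$. It remains to compare the two averages of $\rho(F(a),H(b))$.

Let $\tau\geq1$. On the set where $|F(a)|>\tau$ or $|H(b)|>\tau$, the function $|\rho|$ is at most $C$ times the sum of
\[
\big(\mathbf 1_{|F|>\tau}|F|^{q-1}\big)(a)\,|H(b)|,\qquad \big(\mathbf 1_{|F|>\tau}|F|\big)(a)\,|H(b)|^{q-1},
\]
and of the two products obtained by exchanging the roles of $F$ and $H$. By Markov's inequality, each of these has $\E_0$-average at most $C/\tau$. By \eqref{E-mix}, its $\E_R$-average is at most $C/\tau+C\lambda^{2/p}$.

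On the complementary set, cut $[-\tau,\tau]^2$ into $m^2$ equal squares. On each of them $\rho$ is bounded by $C\tau^p$ and varies by at most $C\tau^p/m$. The two probabilities that $(F(a),H(b))$ falls in a given square differ by at most $\lambda$. Altogether,
\[
\big|\E_R|F(a)-H(b)|^q-1\big|\leq C\big(\tau^{-1}+\lambda^{2/p}+\tau^p m^{-1}+\tau^pm^2\lambda\big).
\]
We choose $\tau$, then $m$, and then $\lambda$.
\end{proof}

Let $\lambda(p,n)$ be the number given by Lemma \ref{L-sparsify} for some $\e$ with $(1-\e)^{2^n}\geq1/2$.

\begin{proposition}\label{P-fixed}
Consider a tower which satisfies (2) and (3) of Proposition \ref{P-tower} with $\lambda=\lambda(p,n)$. Let $\G$ be any group generated by $S$ in which the relations of the tower hold. If $2\leq q\leq p$ and
\[
2^n\geq12\,(2L)^q,
\]
then $\G$ has property $FL^q$.
\end{proposition}

\begin{proof}
Let $\G$ act by affine isometries on an $L^q$-space. Let $g_j=s_1\cdots s_j$ be the random walk with independent uniform steps in $S^\pm$. Put $K=2^n$ and
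\[
\mathcal D(v):=\E_{s\in S^\pm}\|sv-v\|^q .
\]

We claim that for all vectors $v,v'$ and all $i\leq n$,
\begin{equation}\label{E-hybrid}
\E_{c\in U_i}\|cv-v'\|^q\geq(1-\e)^{2^i-1}\,\E\|g_{2^i}v-v'\|^q.
\end{equation}
This is an equality for $i=0$. For $c=(a,b)\in U_{i+1}$ we have $\|cv-v'\|=\|a^{-1}v'-bv\|$. Lemma \ref{L-sparsify} therefore gives
\[
\E_{c\in U_{i+1}}\|cv-v'\|^q\geq(1-\e)\,\E_{a\in U_i}\E_{b\in U_i}\|abv-v'\|^q.
\]
For fixed $b$, the inductive hypothesis for the vectors $bv,v'$ replaces $a$ by a copy $g$ of $g_{2^i}$. For fixed $g$, the inductive hypothesis for the vectors $v,g^{-1}v'$ replaces $b$ by an independent copy of $g_{2^i}$. This proves \eqref{E-hybrid}.

A cap $c=z_1\cdots z_L$ gives $\|cv-v\|^q\leq L^{q-1}\sum_j\|z_jv-v\|^q$. By (3), the average of this over $U_n$ is at most $3L^q\mathcal D(v)$. Together with \eqref{E-hybrid}, we get
\begin{equation}\label{E-poincare}
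\E\|g_Kv-v\|^q\leq6L^q\,\mathcal D(v).
\end{equation}

Next, every martingale $M_0,\dots,M_K$ with values in an $L^q$-space satisfies
\[
\sum_{j=1}^K\E\|M_j-M_{j-1}\|^q\leq2^q\,\E\|M_K\|^q.
\]
Indeed, for scalar martingales the map $M_K\mapsto(M_j-M_{j-1})_j$ has norm at most 1 for $q=2$ and at most 2 for $q=\infty$. One interpolates, and then integrates over the measure space.

Let $Av:=\E_{s\in S^\pm}sv$ and $v_j:=A^jv$. Then $M_j:=g_jv_{K-j}-v$ is a martingale, and by \eqref{E-poincare},
\[
\sum_{j=0}^{K-1}\E_{s\in S^\pm}\|sv_j-v_{j+1}\|^q\leq6\,(2L)^q\,\mathcal D(v)\leq\frac K2\,\mathcal D(v).
\]
Choose $j$ for which the summand is at most $\mathcal D(v)/2$, and put $v^*=(v_j+v_{j+1})/2$. Since
\[
2\|sv^*-v^*\|\leq\|sv_j-v_{j+1}\|+\|s^{-1}v_j-v_{j+1}\|,
\]
we have $\mathcal D(v^*)\leq\mathcal D(v)/2$. As $A$ is 1-Lipschitz, we also have $\|v^*-v\|\leq K\|Av-v\|\leq K\mathcal D(v)^{1/q}$. Iterating $v\mapsto v^*$ gives a Cauchy sequence, whose limit is fixed by $S$.
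\end{proof}

\section{Weighted walls}\label{S-walls}

Fix $p>2$ for the rest of the paper. For an integer $\kappa\geq4$, put $k=2^\kappa$ and $L(\kappa)=8k$, and let $n(\kappa)\geq1$ be the largest integer such that
\[
2^{n(\kappa)}\leq\frac{2^{p\kappa}}{2(\kappa+1)^2}.
\]
A tower of height $n(\kappa)$ and length $L(\kappa)$ is said to be \emph{of type $\kappa$}. Observe that for each $q<p$,
\begin{equation}\label{E-param}
2^{n(\kappa)}\geq12\,(2L(\kappa))^q\quad\text{for all sufficiently large }\kappa .
\end{equation}

In this section we consider a countable sparse presentation in which each tower is of type $\kappa$ for some $\kappa\geq4$, which may depend on the tower. Let $\G$ be the group it defines, and $X$ the universal cover of the presentation complex. We identify the vertices of $X$ with the elements of $\G$.

Make each triangle a Euclidean equilateral triangle of side 1, and each long cell a cone over its boundary made of such triangles. (The words ``edge'' and ``cell'' always refer to the original structure.) Corners then have angle $\pi/3$ or $2\pi/3$.

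\begin{lemma}\label{L-cat}
The space $X$ is CAT(0), and $\G$ is torsion-free. If the presentation is finite, then $\G$ is hyperbolic.
\end{lemma}

\begin{proof}
There is a single shape of triangle, and every cycle in the link of a vertex or of a cone point has at least seven edges. So the link condition holds, and $X$ is CAT(0) by \cite[Chapter II.5]{BH}. The group $\G$ acts freely on this contractible 2-complex, hence it is torsion-free. The link condition also holds if one uses hyperbolic equilateral triangles with angles $2\pi/7$, and this gives the last assertion.
\end{proof}

For $h\geq0$ let
\[
m_h:=\Big\lceil\frac{2^{ph}}{(h+1)^2}\Big\rceil\leq\frac{2\cdot2^{ph}}{(h+1)^2}.
\]
Then $m_0=1$. Since $h+\kappa+1\leq(h+1)(\kappa+1)$, we have
\begin{equation}\label{E-mass}
\sum_{h\geq 0}m_h2^{-hp}<\infty\qquad\text{and}\qquad 2^{n(\kappa)}m_h\leq m_{h+\kappa}.
\end{equation}

Assign to each generator a set of weighted \emph{tracks}. A base generator has $m_h$ tracks of weight $2^{-h}$ for each $h\geq0$. The set of tracks of $c=(a,b)$ is the disjoint union of those of $a$ and those of $b$, where a letter and its inverse have the same tracks. Thus a generator in the top floor of a tower of type $\kappa$ has $2^{n(\kappa)}m_h$ tracks of weight $2^{-h}$.

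In each relation, we partition the tracks on the sides into \emph{junctions}.
\begin{itemize}
\item In a triangle $c=ab$, each track of $c$ is paired with its copy on $a$ or on $b$.
\item In an octagon, each track is paired with a track of the same weight on the opposite side.
\item In a cap $c=z_1\cdots z_{8k}$ of type $\kappa$, call $z_i$ \emph{active} if $i$ is even and lies in $(k,2k]\cup(5k,6k]$. There are $k$ active sides. Each track of $c$, of weight $2^{-h}$ say, forms a junction with one track of weight $2^{-h-\kappa}$ on each active side. This is possible by \eqref{E-mass}. The remaining tracks of $z_i$ are paired with remaining tracks of the same weight of $z_{i+4k}$, for $1\leq i\leq4k$. The numbers agree, because these two sides are both active or both inactive.
\end{itemize}

A junction has at most one track on each side, and two of its sides can be adjacent only at a sharp corner. Furthermore, its weights can be given signs so that their sum around the boundary of the cell is zero. In a pair the two signs are opposite, and in a larger junction the sign of $c$ is opposite to all the others. This determines the signs up to a global change.

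Lift the tracks and junctions to $X$. They are the vertices of a bipartite incidence graph, on which $\G$ acts.

\begin{definition}
A \emph{wall} is a connected component $W$ of this graph. Its \emph{carrier} is the union of the edges under its tracks and of the cells containing its junctions.
\end{definition}

Note that the carrier contains every cell which has a track of $W$ on one of its sides.

\begin{lemma}\label{L-carrier}
Every wall $W$ is a tree, with at most one track over each edge and at most one junction in each cell. Its carrier $Y$ is convex in $X$, and is isomorphic to the complex obtained by gluing these cells along these edges as prescribed by $W$. In the link of a vertex of $Y$, any two points are joined by a path which meets at most two blunt corners.
\end{lemma}

\begin{proof}
Let $\widetilde W$ be the universal cover of $W$. Take one edge for each track of $\widetilde W$ and one cell for each junction of $\widetilde W$, and glue them according to incidence. The resulting tree of cells $\widetilde Y$ is complete and simply connected, and it maps to $X$. We show that this map is a local isometry.

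This is clear away from the vertices, since along an edge carrying a track the map is a local homeomorphism, and any other edge of $\widetilde Y$ lies in a single cell.

The link $\Lk_y$ of a vertex $y$ of $\widetilde Y$ is a tree, and the map $\Lk_y\to\Lk$ is locally injective. Only edges carrying tracks give interior vertices of $\Lk_y$, and a corner between two such edges is sharp. Hence a reduced path in $\Lk_y$ meets at most two blunt corners, namely its first and last ones.

Suppose that two points $x,x'\in\Lk_y$ have images at distance less than $\min(\pi,d(x,x'))$. A shortest path between the images meets at most four corners. It differs from the image of the reduced path from $x$ to $x'$, which is also reduced. The union of the two paths then contains a cycle with at most six blunt corners, contradicting sparsity. So $\Lk_y\to\Lk$ preserves distances truncated at $\pi$, which means that $\widetilde Y\to X$ is isometric near $y$.

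By \cite[Proposition II.4.14]{BH}, the map $\widetilde Y\to X$ is an isometric embedding. In particular $\widetilde W=W$, and the lemma follows.
\end{proof}

Since $W$ is a tree, the signs at its junctions can be chosen compatibly, in exactly two ways. Each choice defines a 1-cochain $\omega$ on $X$. Its value is plus or minus the weight on an edge which carries a track of $W$, and zero on other edges. It is closed, by the choice of signs. Let $\cW$ be the countable set of walls equipped with such a choice. As $X$ is simply connected, we can define a function $b(g)$ on $\cW$ by
\[
b(g)(\omega):=\int_1^g\omega\qquad(g\in\G).
\]

\begin{proposition}\label{P-cocycle}
For every $r\geq p$, the formula $g\cdot f=f(g^{-1}\,\cdot)+b(g)$ defines an affine isometric action of $\G$ on $\ell^r(\cW)$.
\end{proposition}

\begin{proof}
We have $b(gg')(\omega)=b(g)(\omega)+b(g')(g^{-1}\omega)$. By Lemma \ref{L-carrier}, the tracks over an edge lie in distinct walls. So for a base generator $s$,
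\[
\|b(s)\|_r^r=2\sum_{h\geq0}m_h2^{-hr},
\]
which is finite by \eqref{E-mass}. The base generators generate $\G$, so $b$ takes its values in $\ell^r(\cW)$.
\end{proof}

\section{Critical exponents I: finitely generated groups}\label{S-I}

By \eqref{E-param}, towers of increasing type give $FL^q$ for $q$ approaching $p$, while the walls of \S\ref{S-walls} are compatible with all types at once. It remains to place infinitely many towers in one finitely generated group.

\begin{proof}[Proof of Theorem \ref{T-all}]
Let $N_0$ be a large absolute constant. For each $N\geq N_0$ take an alphabet $S_N$ of size $N$. For each $\kappa\geq4$, Proposition \ref{P-tower} provides a tower of type $\kappa$, with $\lambda=\lambda(p,n(\kappa))$, over some alphabet $S_{N_\kappa}$. We take the $N_\kappa$ to be distinct. The resulting presentation is sparse, and the vertices in $S_N^\pm$ have degree at most $N^{1/10}$ in $\Lambda$.

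Now, for $N=N_0,N_0+1,\dots$, use the greedy procedure to add:
\begin{itemize}
\item an octagon $s=z_1\cdots z_7$ with $z_j\in S_{N+1}$ for each $s\in S_N$;
\item an octagon $s=z_1\cdots z_7$ with $z_j\in S_N$ for each $s\in S_{N+1}$.
\end{itemize}
These relations increase each degree by at most 100 in total, and their edges join equal or consecutive alphabets. Hence balls of radius 5 centred in $S_N^\pm\cup S_{N+1}^\pm$ have $O(N^{1/2})$ vertices, with an absolute constant. Thus \eqref{E-greedy} holds if $N_0$ is large enough.

We obtain a sparse presentation of a group $\G$, which is torsion-free by Lemma \ref{L-cat}. Because of the octagons, \emph{each} alphabet $S_N$ generates $\G$.

Let $2\leq q<p$. By \eqref{E-param}, Proposition \ref{P-fixed} applies to the tower of type $\kappa$ when $\kappa$ is large. So $\G$ has $FL^q$. In particular $\G$ has property T, and hence $FL^q$ for $1<q<2$ as well \cite[Theorem 1.3]{BFGM}.

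Finally, let $r\geq p$. We show that the action of Proposition \ref{P-cocycle} is unbounded. By the bound on the size of balls, there are $s,t\in S_{N_0}$ with
\[
d_\Lambda(s^{-1},t)\geq3,\qquad d_\Lambda(t^{-1},s)\geq3.
\]
Consider the path labelled $stst\cdots$. At each of its vertices, any path in the link between the two consecutive edges contains at least three blunt corners. So the angles are at least $\pi$, and the path is a geodesic.

If a wall had tracks over two edges of this geodesic, then its carrier, being convex, would contain two consecutive edges. This contradicts the last assertion of Lemma \ref{L-carrier}. Therefore
\[
\|b((st)^j)\|_r^r=2j\,\|b(s)\|_r^r\xrightarrow[j\to\infty]{}\infty .\qedhere
\]
\end{proof}

\begin{remark}
The unbounded actions are on sequence spaces. So every $p>2$ is also a critical exponent for the fixed point property on $\ell^p$-spaces, as studied in \cite{LO}.
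\end{remark}

\section{Critical exponents II: hyperbolic groups}\label{S-II}

In this section the presentation is sparse and consists of a single tower, of type $\kappa\geq4$ and height $n$, over an alphabet $S$. Thus $X$ is locally finite, and $k\geq16$.

\begin{proposition}\label{P-proper}
There is $c>0$ such that $\|b(g)\|_p^p\geq c\,|g|_S$ for every $g\in\G$.
\end{proposition}

\begin{proof}
Let $\gamma$ be the CAT(0) geodesic from $1$ to $g$. It is a concatenation of \emph{pieces}, each of which is either an edge or a segment through the interior of a cell. Cells are convex by Lemma \ref{L-carrier}, and their corners have angles less than $\pi$. So for each cell $C$, the set $\gamma\cap C$ is either a piece through the interior of $C$, or is contained in one side of $C$.

The \emph{arc} of a piece through a cell $C$ is a shortest path in $\partial C$ between its endpoints. The arc of an edge is the edge itself. Call a cap \emph{deep} if $\gamma$ has a piece through its interior whose arc has length at least 10.

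Concatenating the arcs gives a path from $1$ to $g$ in the 1-skeleton, and thus an integral 1-chain $\zeta'$. Let $\zeta$ be the chain obtained from $\zeta'$ by replacing each composite edge with the corresponding path of base edges, using the triangles. Then
\[
b(g)(\omega)=\omega(\zeta')=\omega(\zeta)\qquad(\omega\in\cW).
\]
We shall use the following observation. If the arc of a piece meets the interior of an edge which carries a track of a wall, then the piece lies in the carrier of that wall.

\emph{Step 1: there are at most $\|b(g)\|_p^p$ deep caps.} Let $C$ be a deep cap, with arc $I$. Let $z_i$ be a side containing the midpoint of $I$, or an adjacent side if that side is the composite one. Then $z_i$ lies in the interior of $I$. Its partner $z_{i\pm4k}$ lies within distance 3 of the midpoint of the complementary arc, hence in the interior of that arc. The tracks of weight 1 on these two sides form a junction. Let $W$ be its wall and $Y$ its carrier.

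The endpoints of $\gamma\cap C$ do not lie on these two sides, so $Y$ coincides with $C$ near them. Since $\gamma\cap Y$ is connected, $\gamma\cap Y=\gamma\cap C$. By the observation, only the arc $I$ contributes to $\omega(\zeta')$, where $\omega$ is a cochain of $W$. Hence $|\omega(\zeta')|=1$. Distinct deep caps give distinct walls, because $\gamma\cap Y$ determines $C$.

\emph{Step 2: at most $\|b(g)\|_p^p$ edges of $\supp\,\zeta$ are at distance more than $n$ from every deep cap.} Let $e$ be such an edge, $W$ the wall of its track of weight 1, and $Y$ the carrier. We claim that $e$ is the only edge of $\supp\,\zeta$ which carries a track of $W$. This implies that $|\omega(\zeta)|\geq1$, and that distinct edges $e$ give distinct walls, so the claim proves Step 2.

Deleting from $W$ the junctions in caps cuts it into \emph{branches}. A branch consists of one track over a base edge, together with its copies over the composite edges whose words pass through that edge. It lies within distance $n$ of its base edge. If its base edge is in $\supp\,\zeta$, then one of its edges is in $\supp\,\zeta'$.

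So if the claim fails, there are edges $u,u'\in\supp\,\zeta'$ which carry tracks of $W$, the first in the branch of $e$ and the second in another branch. The path in $W$ from the first track to the second leaves the branch of $e$ through a cap $C$. It enters $C$ by a side $e_1$, along a track of weight 1, and leaves by a side $e_2$. Either $e_1$ is the composite side and $e_2$ is active, or $e_1$ and $e_2$ are partners. In both cases
\[
d_{\partial C}(e_1,e_2)\geq k\geq16 .
\]
The cap $C$ is within distance $n$ of $e$, so it is not deep. Let $J$ be the arc of the piece through the interior of $C$ if there is one, and $J=\gamma\cap C$ otherwise. Then $J$ contains $\gamma\cap\partial C$ and has diameter less than 10 in $\partial C$.

Choose pieces $\sigma$ and $\sigma'$ whose arcs meet the interiors of $u$ and $u'$ respectively. They lie in $Y$, and so does the part of $\gamma$ between them. If $\sigma$ passes through the interior of $C$, then $u=e_1$, and so $e_1$ meets $J$. Otherwise $\sigma$ lies in the part $Y_1$ of the tree of cells $Y$ which is attached to $C$ along $e_1$. Now $\sigma'$ either passes through the interior of $C$ or lies in the part attached along $e_2$, so it is not contained in $Y_1$. Then $\gamma$ meets $e_1$, and again $e_1$ meets $J$. By symmetry $e_2$ meets $J$. This contradicts the bound on the diameter of $J$, and proves the claim.

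The number of edges within distance $n$ of a cap is bounded independently of the cap. So Steps 1 and 2 give $|\supp\,\zeta|\leq c^{-1}\|b(g)\|_p^p$ for some $c>0$ independent of $g$. Since $\partial\zeta=g-1$, the support of $\zeta$ contains a path of base edges from $1$ to $g$. Therefore $|g|_S\leq|\supp\,\zeta|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-hyp}]
Choose $\kappa\geq4$ such that the inequality in \eqref{E-param} holds for $q$. Let $\G$ be presented by a tower of type $\kappa$ given by Proposition \ref{P-tower}, with $\lambda=\lambda(p,n(\kappa))$. It is torsion-free and hyperbolic by Lemma \ref{L-cat}. It is nontrivial because $b\neq0$, and hence infinite. It has $FL^r$ for $2\leq r\leq q$ by Proposition \ref{P-fixed}, and therefore for $1<r<2$ by \cite[Theorem 1.3]{BFGM}. The action on $\ell^p$ is given by Propositions \ref{P-cocycle} and \ref{P-proper}.
\end{proof}

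\begin{proof}[Proof of Corollary \ref{C-proper}]
Let $2\leq q_1<q_2<\cdots$ converge to $p$. Let $\G_i$ be the group given by Theorem \ref{T-hyp} for $q_i<p$, and put $\G=\bigoplus_i\G_i$. For each $1<q<p$, the group $\G$ contains an infinite subgroup with $FL^q$, so it has no proper action on an $L^q$-space.

On the other hand, rescale the action of $\G_i$ on $\ell^p$ so that $\|g\cdot0\|_p^p\geq i\,|g|$. The $\ell^p$-sum of these actions is a proper action of $\G$. Hence $p'(\G)=p$.
\end{proof}

\end{document}
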